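# Stable birational types of hypersurfaces have maximal variation

Claude

*Autonomous unpublished manuscript*

**Abstract.** For all but finitely many pairs $(d,n)$ with $d\ge4$ and $n\ge3$, we prove that the stable birational type of a very general complex hypersurface $X$ of degree $d$ and dimension $n$ determines its rational Hodge structure. Consequently only finitely many smooth hypersurfaces of degree $d$ are stably birational to $X$, and in the range of the generic Torelli theorem $X$ is the only one.

## 1. Introduction

We work over $\mathbb C$. A hypersurface of *type* $(d,n)$ is a smooth hypersurface of degree $d$ in $\mathbb P^{n+1}$. Cycles have integer coefficients unless stated otherwise.

**Previous results.** Shinder [Shi] proved that if one Fano hypersurface of type $(d,n)$ is stably irrational, then two very general ones are not stably birational. Extensions appear in [Sch2, NO]. Following Schreieder [Sch1], the hypothesis was proved for all $d\ge5$ by Hotchkiss [Hot] and for all $d\geq 4$ by Böhning, von Bothmer, Pirutka and Zhang [BBPZ]. The conclusion is that each stable birational class has codimension at least one in moduli.

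The strongest result so far is due to Voisin [V2]: a very general cubic or quartic *threefold* is determined, among hypersurfaces of its type, by its stable birational class. Her results in dimension $n\ge4$ assume that the very general hypersurface has no *cohomological* decomposition of the diagonal, which she records as not established. For $n\ge5$ they also assume cases of the integral Hodge conjecture. The results of [Hot, BBPZ] exclude only Chow decompositions, and Ottem [Ott] showed that the two notions differ.

**New results.** Call $(d,n)$, with $n\ge3$, *admissible* if $d\ge n+2$ (the classical non-Fano case) or if it lies in the following range.

| degree $d$ | $4$ | $5$ | $6$ | $\ge7$ |
|---|---|---|---|---|
| dimension $n$ | $\ge136$ | $\ge38$ | $\ge12$ | $\ge7$ |

All pairs with $d\ge8$ are admissible, and so are all but finitely many with $d\ge4$.

**Theorem A.** *Let $X$ be a very general hypersurface of admissible type $(d,n)$.*

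1. *If a smooth projective variety $Y$, of any dimension, is stably birational to $X$, then $H^n(X,\mathbb Q)_{\rm prim}$ embeds in $H^n(Y,\mathbb Q)$ as a Hodge structure.*
2. *Up to projective equivalence, only finitely many hypersurfaces of type $(d,n)$ are stably birational to $X$. No smooth hypersurface of another dimension, or of smaller degree, is stably birational to $X$.*
3. *Suppose that $d\nmid n+2$, that $4\nmid n$ if $d=4$, and that $n\not\equiv1\pmod 6$ if $d=6$. Then every hypersurface of type $(d,n)$ stably birational to $X$ is isomorphic to $X$.*

The conditions in (3) are those of Donagi's generic Torelli theorem. The same conclusion holds for any admissible type for which generic Torelli holds with rational coefficients; see [CG, V1] for the three excluded series.

Theorem A follows from the next result. It proves the hypothesis of [V2] on the diagonal, in a stronger form that makes the integral Hodge conjecture unnecessary.

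**Theorem B.** *Let $X$ be a very general hypersurface of admissible type $(d,n)$. Every $n$-cycle supported on $D\times X$, with $D\subsetneq X$ closed, acts on $H^n(X,\mathbb Q)_{\rm prim}$ by an even integer. In particular, $X$ has no cohomological decomposition of the diagonal.*

We obtain nothing new for cubics or for the finitely many remaining Fano types.

**Method and credit.** We degenerate affine hypersurfaces to quadric bundles over a product $A$ of elliptic curves. A cycle as in Theorem B kills the holomorphic volume form of $A$. A chain of congruences modulo $2$ then connects its eigenvalue on that form with its eigenvalue on the middle cohomology.

The passage from the diagonal to Torelli is Voisin's [V2]. Affine degenerations are used in [LS], and Pfister forms in [CTO, Sch1]. The weighted degeneration and the binomial quadrics in §6 adapt [BBPZ]. The congruences are modelled on Rost's degree formula [Mer] and Vishik's excellent connections [Vis]. The new point is to prove them for correspondences that do not respect the map to $A$.

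## 2. Theorem B implies Theorem A

Put $H=H^n(X,\mathbb Q)_{\rm prim}$. The monodromy group has finite index in the isometry group of the primitive lattice [Bea]. So for very general $X$ the Hodge structure $H$ is irreducible with endomorphism ring $\mathbb Q$, and every $n$-cycle on $X\times X$ acts on it by an integer.

(1) By Voisin's appendix to [Shi] (Proposition 1 and Remark 2), there are degree-preserving correspondences $\Gamma$ from $X$ to $Y$ and $\Gamma'$ from $Y$ to $X$ with $\Gamma'\circ\Gamma=\Delta_X+Z$, where $Z$ is supported on some $D\times X$. By Theorem B the composite acts on $H$ by an odd integer. Hence $\Gamma'^*$ is injective on $H$.

(2) Let $X'$ be a smooth hypersurface stably birational to $X$. By (1) and a comparison of Betti numbers, $X'$ has dimension $n$ and degree at least $d$. If its degree is $d$, then $H\cong H^n(X',\mathbb Q)_{\rm prim}$, compatibly with the polarizations up to a positive scalar.

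The finiteness assertion is invariant under $\operatorname{Aut}(\mathbb C)$. In proving it we may therefore let $X$ avoid countably many proper analytic subsets as well.

Let $U$ be a connected finite étale cover of the space of smooth hypersurfaces, with neat monodromy group $M$. Then $M$ is a lattice in $\mathbf G(\mathbb R)$, where $\mathbf G$ is the group of similitudes of $H$ modulo scalars. By [Gr2, §9], the period map extends to a proper map $U'\to M\backslash\mathbb D$ on a partial compactification of $U$. The monodromy cover of $U'$ thus maps onto an irreducible closed analytic subset $\Pi$ of the period domain $\mathbb D$.

Some $g\in\mathbf G(\mathbb Q)$ carries a fixed period point of $X$ in $\Pi$ to a period point of $X'$ in $\Pi$. Since $X$ is very general, $g\Pi=\Pi$. The Lie algebra of the stabilizer of $\Pi$ is normalized by $M$, so it is an ideal of the simple Lie algebra of $\mathbf G(\mathbb R)$. It is not the whole algebra, because $H$ has level at least $3$ and Griffiths transversality gives $\dim\Pi<\dim\mathbb D$. So the stabilizer is discrete and contains $M$ with finite index.

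Hence $X'$ lies in one of finitely many fibres of $U'\to M\backslash\mathbb D$. Each fibre has finitely many irreducible components. By infinitesimal Torelli [Gr1], each component contributes at most one projective equivalence class.

(3) In this range, Donagi's theorem [Don], in its rational form [V1, Theorem 0.2 and the accompanying remarks], says that a hypersurface of type $(d,n)$ with the same rational primitive Hodge structure as a very general $X$ is isomorphic to $X$. ∎

If $d\ge n+2$, Theorem B holds because the cycle kills $H^{n,0}(X)\neq0$. The rest of the paper treats the range in the table.

## 3. A property that specializes

A smooth quasi-projective scheme $V$ of pure dimension $n$ has **property (D)** if there are an odd integer $e$, a closed subset $D\subset V$ with $\dim D<n$, and an $n$-cycle $Z$ supported on $D\times V$ such that
$$[Z]=e[\Delta_V]\quad\text{in }H^{2n}(V\times V,\mathbb Q).$$
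The cycle is integral, but the cohomology is rational. Property (D) passes to open subsets.

**Lemma 3.1.** *Let $M\to B$ be a smooth morphism with $B$ smooth. If a class in $H^*(M,\mathbb C)$ vanishes on the fibres over a classically dense subset of $B$, it vanishes on every fibre.*

*Proof.* The map is a submersion, so a compact topological cycle in one fibre is homologous in $M$ to a cycle in each nearby fibre. ∎

**Lemma 3.2.** *Let $\mathcal V\to B$ be smooth and quasi-projective of relative dimension $n$, with $B$ smooth and irreducible. Suppose that the points whose fibres have (D) are not contained in a countable union of proper closed subsets. Then every fibre has (D).*

*Moreover, there are a proper surjection $B'\to B$ with $B'$ smooth and irreducible, an odd integer $e$, a nowhere dense closed subset $\mathcal D\subset\mathcal V_{B'}$, and a codimension $n$ cycle $\mathcal Z$ on $\mathcal V_{B'}\times_{B'}\mathcal V_{B'}$, supported on $\mathcal D\times_{B'}\mathcal V_{B'}$, whose Gysin restriction to every fibre has class $e[\Delta]$.*

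*Proof.* Choose a countable algebraically closed field of definition $k_0$ and a $k_0$-generic point whose fibre has (D). Spread out $Z$ and $D$, compactify and resolve the new base over $B$, and take closures. This gives $B'$, $\mathcal D$ and $\mathcal Z$, with the required equality at a $k_0$-generic point of $B'$. By generic topological triviality the equality holds on a dense open set, and by Lemma 3.1 it holds everywhere.

Given a point of $B'$, restrict to a smooth curve through it and a general point, and discard the vertical components of the cycle. What remains is supported over the closure of the generic fibre of $\mathcal D$. All fibres of this closure have dimension less than $n$, which gives (D). ∎

## 4. Quadrics over a product of elliptic curves

### 4.1. Set-up

Fix algebraically independent $\tau_1,\dots,\tau_m\in\mathbb C$, and consider the elliptic curves
$$E_i:\ v_i^2=x_i+x_i^{-1}+\tau_i,\qquad j(E_i)=256\,\frac{(\tau_i^2-3)^3}{\tau_i^2-4}.$$
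Put $A=E_1\times\dots\times E_m$, $K=\mathbb C(A)$ and $x_I=\prod_{i\in I}x_i$. Let $G_\rho\subset K^*/K^{*2}$ be the subgroup generated by $x_1,\dots,x_\rho$.

The function $\sqrt{x_i}$ defines a nontrivial étale double cover of $E_i$. Choose a basis $\alpha_i,\beta_i$ of $H^1(E_i,\mathbb Z)$ such that $\alpha_i$ reduces to the class of this cover. Put $\omega=\alpha_1\cdots\alpha_m$ and $\omega'=\beta_1\cdots\beta_m$.

The Hodge group of $A$ is $\mathrm{SL}_2^m$. Hence $T=\bigotimes_iH^1(E_i,\mathbb Q)$ is absolutely irreducible and occurs once in $H^*(A,\mathbb Q)$. So $z\in CH_m(A\times A)$ acts on $T$ by an integer
$$\delta(z)=\pm\int_z\omega'\times\omega,$$
which is unchanged by transposition. For a cycle on a variety proper over $A\times A$, we apply $\delta$ to its push-forward.

We use the following standard consequence of mixed Hodge theory.

**(H)** On a smooth projective $m$-fold, the class of a nonzero holomorphic $m$-form is nonzero on every dense Zariski open set $U$, and zero on its complement. In particular, an $m$-dimensional self-correspondence whose class vanishes on $U\times U$ kills all holomorphic $m$-forms.

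Since $T_{\mathbb C}$ contains the holomorphic volume form $\Omega$, the number $\delta(z)$ depends only on $z|_{U\times U}$.

Let $Q$ be a smooth quadric over $K$, with a smooth projective model $Y\to U$ over a dense open subset of $A$. A *cycle on $Q\boxtimes Q$* means a cycle class $Z$ on $Y\times_{\mathbb C}Y$, where $U$ may be shrunk at will. For $u,u'\in CH^*(Q)_{\mathbb Q}$ such that $Z\cdot(u\times u')$ has dimension $m$, put
$$\langle Z;u,u'\rangle=\delta\big(Z\cdot(u\times u')\big).$$
Correspondences over $K$ act on each factor separately, and the projection formula holds.

Write $h$ for the hyperplane class. The group $CH^*(Q)_{\mathbb Q}$ is spanned by the powers of $h$ and the *primitive* classes, meaning middle-dimensional classes of degree zero. These are multiples of the difference of the two rulings.

### 4.2. Pfister quadrics

Fix $2\le\rho\le m$ and put $b=2^{\rho-1}-1$. Let $P$ be the Pfister quadric
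$$\sum_{I\subset\{1,\dots,\rho\}}x_Iy_I^2=0,$$
of dimension $2b$ over $K$. It has a smooth projective model $\mathcal P\to A$, obtained by twisting the complex quadric $\bar P=\{\sum y_I^2=0\}$ by the étale cover defined by $\sqrt{x_1},\dots,\sqrt{x_\rho}$.

Let $N\subset P$ be a coordinate subquadric of dimension $b$, with model $\mathcal N\subset\mathcal P$. Modulo torsion, $[\mathcal N]=h^b$ and $c(-T_{\mathcal N})=(1+2h)(1+h)^{-b-2}$. Since $b+1$ is a power of $2$,
$$c_i(-T_{\mathcal N})\equiv h^i\quad\text{modulo $2$ and torsion},\qquad 0\le i\le b.\tag{1}$$

**Lemma 4.1.** *The quadric $P$ is anisotropic, and $\delta$ is even on $CH_m(A\times\mathcal P)$.*

*Proof.* The image of $\omega$ in $H^m(K,\mathbb Z/2)$ is the symbol $(x_1,\dots,x_m)$. It is nonzero, by an argument of Gabber [Gab]. Choose a valuation on $\mathbb C$, trivial on $\mathbb Q$, for which every $\tau_i^{-1}$ lies in the maximal ideal, and let $\kappa$ be its residue field. Take the Gauss extension to $\mathbb C(x_1,\dots,x_m)$. By Hensel's lemma, $K$ embeds in the henselization. There the symbol specializes to the nonzero symbol $(x_1,\dots,x_m)$ over $\kappa(x_1,\dots,x_m)$.

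The symbol vanishes over any field over which $P$ has a point [EKM]. So $P$ is anisotropic.

Now let $W$ resolve an $m$-dimensional subvariety of $A\times\mathcal P$. We may assume that both projections $f,g:W\to A$ are dominant. Then $g^*\omega$ vanishes modulo $2$ on a dense open subset of $W$. Hence $f_*g^*\omega=\delta(W)\omega$ vanishes modulo $2$ on a dense open subset of $A$, and $\delta(W)$ is even. ∎

**Lemma 4.2.** *Let $M$ be a smooth projective variety defined over an algebraically closed subfield of $\mathbb C$ not containing $\tau_m$. For any cycle $\Gamma$ on $E_m\times E_m\times M$, the Künneth component of $[\Gamma]$ in $\operatorname{End}H^1(E_m,\mathbb Q)\otimes H^*(M,\mathbb Q)$ equals $\mathrm{id}\otimes[\Gamma']$ for an integral cycle $\Gamma'$ on $M$.*

*Proof.* Keeping $M$ fixed, spread out $\Gamma$ over a smooth irreducible base mapping properly onto the line $\{\tau_m\ne\pm2\}$. The component is invariant under a finite index subgroup of $\mathrm{SL}_2(\mathbb Z)$, so it has the constant form $\mathrm{id}\otimes\gamma$.

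Specialize to the curve $E$ with $\tau_m=\sqrt3$. It has an automorphism $\phi$ of order $3$, with trace $-1$ on $H^1$. Intersect the specialized cycle with $\mathrm{graph}(\phi)-E\times0-0\times E$ and push forward to $M$. The result has class $\pm\gamma$. ∎

We use the Steenrod operations $\mathrm{St}^i:CH^j/2\to CH^{j+i}/2$ on smooth varieties [Bro, EKM]. They have the following properties.

- They commute with pull-back, and $\mathrm{St}^0$ is the identity.
- If $y$ has codimension $j$, then $\mathrm{St}^jy=y^2$ and $\mathrm{St}^iy=0$ for $i>j$.
- The operations $\mathrm{St}_p=\sum_ic_{p-i}(-T_M)\,\mathrm{St}^i$ on a smooth variety $M$ commute with proper push-forward.
- Over $\mathbb C$, the cycle map takes $\mathrm{St}^i$ to $Sq^{2i}$.

**Proposition 4.3.** *Every cycle $\Gamma$ of codimension $m+b$ on $P\boxtimes P$ satisfies*
$$\langle\Gamma;h^{2b},h^b\rangle\equiv\langle\Gamma;h^b,h^{2b}\rangle\pmod4 .$$

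*Proof.* Extend $\Gamma$ to $\mathcal P\times\mathcal P$. The curves $E_{\rho+1},\dots,E_m$ are direct factors of $\mathcal P$, so Lemma 4.2 reduces us to the case $m=\rho$.

By Lemma 4.1, $\nu=\frac12\delta\bmod2$ is a homomorphism on $CH_m/2$ of each of $A\times\mathcal P$, $A\times\mathcal N$ and $\mathcal N\times\mathcal N$. It commutes with push-forward and kills torsion classes. Let $W=\Gamma|_{\mathcal N\times\mathcal N}$, a cycle of dimension $m+b$. By symmetry between the factors, it suffices to prove
$$\nu(\mathrm{St}_bW)=\nu(W\cdot h^b),\tag{2}$$
where $h$ comes from the second factor. Below, $\omega'$ comes from the first factor and $\omega$ from the second.

*Case $\rho=2$.* Here $b=1$. The variety $\mathcal N$ is the bundle of isotropic lines in the complexification of a real bundle $\mathcal E$, a sum of three distinct flat line bundles with classes in $G_2$. Thus $w_2(\mathcal E)\equiv\omega$. Taking real parts embeds $\mathcal O(-1)$ as a real plane bundle in the pull-back of $\mathcal E$, so $h\equiv w_2(\mathcal E)$. Hence $h+\omega=2\xi$ for some $\xi\in H^2(\mathcal N,\mathbb Z)$.

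By linearity we may take $W$ to be a smooth projective threefold mapping to $A\times\mathcal N$. Since $T$ is orthogonal to algebraic classes on $A$, we have $\int_W\omega'\gamma=0$ for every algebraic class $\gamma$. Steenrod squares vanish on a torus, so the Wu and Cartan formulas give, modulo $2$,
$$\tfrac12\int_Wc_1(W)\,\omega'\omega=\int_Wc_1(W)\,\omega'\xi\equiv\int_WSq^2(\omega'\xi)\equiv\int_W\omega'\xi^2=\tfrac12\int_Wh\,\omega'\omega .$$
This is (2).

*Case $\rho\ge3$.* Let $y\in CH^m(A\times\mathcal P)$ be the push-forward of $\Gamma|_{\mathcal N\times\mathcal P}$. Its restriction to $A\times\mathcal N$ is the push-forward of $W$. By (1),
$$\nu(\mathrm{St}_bW)=\sum_{i=0}^b\nu\big(h^{2b-i}\,\mathrm{St}^iy\big).$$
The term $i=0$ is the right side of (2). We show that the other terms vanish.

The classes $\omega,\omega'$ are Poincaré dual to real $m$-tori $\mathbb T,\mathbb T'\subset A$. Every $\alpha_i$ vanishes on $\mathbb T$, so $\mathcal P|_{\mathbb T}=\mathbb T\times\bar P$. Thus, up to sign, $\delta$ is integration over $\mathbb T'\times\mathbb T\times\bar P$.

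For $0<i<b$ we have $h^{2b-i}=2[\mathbb P^i]$ on $\bar P$, so the $i$-th term is
$$\int_{\mathbb T'\times\mathbb T\times\mathbb P^i}Sq^{2i}[y].$$
This is zero by the Cartan formula, because positive squares vanish on tori and on $H^0(\mathbb P^i)$.

It remains to treat $i=b$. If $\rho\ge4$, then $b>m$ and $\mathrm{St}^by=0$. If $\rho=3$, then $b=m=3$ and $\mathrm{St}^3y=y^2$. On $\mathbb T'\times\mathbb T\times\bar P$ write
$$[y]=y_0+y_1h+y_2h^2+\gamma,\qquad y_j\in H^{6-2j}(\mathbb T'\times\mathbb T,\mathbb Z),\quad\gamma\in H^6(\bar P,\mathbb Z).$$
Then
$$\int h^3y^2=2\int y_0\int_{\bar P}\gamma h^3+4\int y_1y_2 .$$
The number $\int_{\bar P}\gamma h^3=\delta(y\cdot h^3\cdot\Delta_A)$ is even by Lemma 4.1. So $\nu(h^3y^2)=0$. ∎

For a quadric $Q$ of dimension $2l$ over $K$ and a cycle $Z$ of dimension $m+2l$ on $Q\boxtimes Q$, put
$$\lambda_i(Z)=\tfrac12\langle Z;h^{l+i},h^{l-i}\rangle,\qquad -l\le i\le l.$$

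**Corollary 4.4.** *Let $2^{\rho-2}\le s\le b$. Suppose that $Q$ is defined by the orthogonal sum of a hyperbolic form and a diagonal form $q_1$ whose $2s+2$ entries represent distinct elements of $G_\rho$. If $s=b$, suppose also that*
$$\langle Z;h^l,u\rangle=\langle Z;u,h^l\rangle=0\quad\text{for every primitive class }u.\tag{3}$$
*Then, for each sign, $\lambda_{\pm s}(Z)$ and $\lambda_{\pm(s-b)}(Z)$ are integers of the same parity.*

*Proof.* Let $Q_1=\{q_1=0\}$. A linear section of $Q$ of codimension $l-s$ is a cone over $Q_1$. Taking cones is a correspondence that sends $h^i$ to $h^{i+l-s}$ and preserves primitive classes. Pulling $Z$ back along it on both factors reduces us to $Q=Q_1$.

We may now choose $N\subset Q\subset P$. Integrality follows from Lemma 4.1.

The Pfister form is hyperbolic over $K(P)$, and $b+2>2^{\rho-1}$. So there is a rational map $P\dashrightarrow N$. Let $\sigma$ be its graph, and write $\sigma_*[N]=\epsilon[N]$.

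The integer $\epsilon$ is odd, by Rost's argument. Indeed, by Springer's theorem $\frac12\deg$ is defined on $CH_0/2$ of $N$ and of $N\times_KN$. By (1) it takes the value $1$ on $\mathrm{St}_b[N]$. Pushing $\mathrm{St}_b(\sigma|_{N\times_KN})$ to the two factors gives $1\equiv\epsilon\pmod2$.

Define $\varphi,\psi:CH^*(P)\to CH^*(Q)$ as follows: $\varphi$ is $\sigma_*$ followed by the inclusion $N\subset Q$, and $\psi$ is $\sigma^*\sigma_*$ followed by restriction to $Q$. Both come from integral correspondences over $K$. Comparing degrees gives, rationally,
$$\varphi(h^{2b})=h^{2s},\quad\varphi(h^b)=\epsilon h^{2s-b},\quad\psi(h^b)=\epsilon,\quad\psi(h^{2b})=\epsilon h^b+u,$$
where $u$ is primitive, and is zero unless $s=b$.

Apply Proposition 4.3 to the pull-back of $Z$ along $\varphi\times\psi$. Using (3), we get $2\epsilon\lambda_s\equiv2\epsilon^2\lambda_{s-b}\pmod4$. Transposing $Z$ gives the other sign. ∎

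## 5. Affine quadric bundles without property (D)

Let $k=2l\ge2$, define $r$ by $2^{r-1}<k+2\le2^r$, and assume $r\le m$. Call a list $c_0,\dots,c_{k+1}$ of Laurent monomials in $x_1,\dots,x_r$ **good** if their square classes are distinct and include all of $G_{r-1}$, and one of the $c_j$ equals $x_1$.

Fix a good list and a dense open set $A^\circ\subset A$ on which all $x_i$ are invertible. Let $\Theta$ be the space of tuples $\theta=(\theta_j,\theta_j')_{0\le j\le k+1}$ for which all the functions $a_j=\theta_j+\theta'_jc_j$ are nonzero. Let $A_\theta\subset A^\circ$ be the open set where they are invertible, and put
$$Y_\theta=\Big\{\sum_{j=0}^{k+1}a_jy_j^2=0\Big\}\subset A_\theta\times\mathbb P^{k+1},\qquad V_\theta=Y_\theta\cap\{y_0\ne0\}.$$
These form smooth families over $\Theta$, of relative dimension $m+k$.

**Proposition 5.1.** *Some $V_\theta$ does not have property (D).*

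*Proof.* Suppose that they all do. Lemma 3.2 gives $\Theta'\to\Theta$, an odd integer $e$, and a cycle $\mathcal Z$. Extend $\mathcal Z$ by closure to the family of the $Y_\theta\times Y_\theta$.

**Step 1. The numbers $\lambda_i$ are constant on $\Theta'$, and $\lambda_l=0$.**

Push forward $\mathcal Z\cdot(h^{l+i}\times h^{l-i})$ and extend it to $A\times A\times\Theta'$. The fibres of this cycle all have the same cohomology class, so $\lambda_i$ is constant.

At a general point, the cycle is supported on $D\times Y_\theta$ with $D\subsetneq Y_\theta$ closed. On the generic quadric, $h^k$ is represented by a zero-cycle disjoint from $D$. So $\lambda_l=0$.

**Step 2. Two double covers.**

Let $t$ be transcendental over $\mathbb Q(\tau_1,\dots,\tau_m)$, and let $f$ be $x_1+t$ or $x_1(x_1+t)$. The double cover $p:C\to E_1$ defined by $\sqrt f$ is branched at two points. Its Prym variety is isogenous to the elliptic curve
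$$E':\ w^2=f\cdot(x_1+x_1^{-1}+\tau_1),$$
whose $j$-invariant is a nonconstant function of $t$.

Put $\tilde A=C\times E_2\times\dots\times E_m$, with covering involution $\iota$. Then
$$H^1(C)\otimes H^1(E_2)\otimes\dots\otimes H^1(E_m)=T^+\oplus T^-,$$
where $T^\pm$ are the eigenspaces of $\iota$. The $j$-invariants of $E',E_1,\dots,E_m$ are algebraically independent. So $T^+$ and $T^-$ are non-isomorphic, absolutely irreducible Hodge structures, each occurring once in $H^m(\tilde A,\mathbb Q)$. The holomorphic $m$-forms on $\tilde A$ are spanned by two forms $\Omega^\pm\in T^\pm_{\mathbb C}$, and every correspondence preserves each of these two lines.

**Step 3. The number $\lambda_0$ is an odd integer.**

Take $a_j=x_1+t$ for the index with $c_j=x_1$, and $a_j=1$ for all other indices. Let $Z$ be the cycle at a point of $\Theta'$ above this parameter, and use Step 2 with $f=x_1+t$.

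Over $\mathbb C(\tilde A)$ the quadric contains conjugate $l$-planes $\Lambda,\Lambda'$ from opposite rulings. We have $\Lambda+\Lambda'=h^l$, and $u=\Lambda-\Lambda'$ satisfies $\deg u^2=2(-1)^l$. Let $\zeta(a,a')$ be the self-correspondence of $\tilde A$ obtained by pulling back $Z$, multiplying by $a\times a'$, pushing forward and taking closures. We compute its action on $\Omega^\pm$.

- The correspondence $\zeta(h^l,h^l)$ is pulled back from $A\times A$. It acts by $4\lambda_0$ on $\Omega^+$ and kills $\Omega^-$.
- The correspondences $\zeta(h^l,u)$ and $\zeta(u,h^l)$ reverse parity under $\iota$. By Step 2 they kill both forms.
- The correspondence $\zeta(u,u)$ kills $\Omega^+$ and acts by $4(-1)^le$ on $\Omega^-$.

To see the last point, shrink the base so that $u$ vanishes rationally on the odd-dimensional quadric bundle $\{y_0=0\}$. Then $u\times u$ lifts to cohomology relative to the complement of the preimage of $V_\theta\times V_\theta$. Its product with the pull-back of $[Z]-e[\Delta]$ is therefore zero. By (H) we may replace $Z$ by $e\Delta$, for which
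$$\zeta(u,u)=2(-1)^le\,\big(\Delta_{\tilde A}-\mathrm{graph}(\iota)\big).$$

Both $\frac12(h^l+u)$ and $\frac12(h^l+(-1)^lu)$ are classes of $l$-planes. So
$$\zeta\big(\tfrac12(h^l+u),\ \tfrac12(h^l+(-1)^lu)\big)$$
is an integral correspondence, and it acts by $\lambda_0$ on $T^+$ and by $e$ on $T^-$. Hence $\frac12(\lambda_0-e)(1+\iota)$ preserves $H^1(C,\mathbb Z)$.

Since $p$ is ramified, $p_*$ is surjective on integral $H^1$ and $p^*$ is injective modulo $2$. So $1+\iota=p^*p_*$ is not divisible by $2$. As $\lambda_0\in\frac12\mathbb Z$, it follows that $\lambda_0-e$ is an even integer.

**Step 4. Let $1\le s\le l$. Define $\rho$ by $2^{\rho-2}\le s<2^{\rho-1}$ and put $b=2^{\rho-1}-1$. Then, for each sign, $\lambda_{\pm s}$ and $\lambda_{\pm(s-b)}$ are integers of the same parity.**

We have $\rho\le r$. Since the list is good, we can choose $2s+2$ indices $j$ with $c_j\in G_\rho$. Put $a_j=c_j$ for these indices and $a_j=1$ for the others. The latter entries form a hyperbolic form. By Step 1 and Corollary 4.4, it remains to verify (3), when $s=b$, at some point of $\Theta'$ above this parameter.

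In that case one of the chosen coefficients is $x_1$. Replace it by $x_1+t$, with $t\in\mathbb A^1$, and choose a smooth irreducible curve $B\to\Theta'$ mapping onto this line in $\Theta$. The discriminant is $x_1(x_1+t)$ modulo squares. Let $\tilde U\to B$ be the corresponding étale double cover of the family of open sets $A_\theta$.

The pulled-back quadric bundle carries an anti-invariant rational cycle class $u$ which is the difference of the rulings on each fibre. One constructs it by adjoining square roots of all the $a_j$ and averaging.

Push forward $\mathcal Z\cdot(h^l\times u)$ and extend it to $A\times\tilde U$. This cycle sends $\Omega$ to a class $\gamma\in H^m(\tilde U,\mathbb C)$. On a very general fibre, $\gamma$ is an anti-invariant holomorphic form obtained from $\Omega$ by a correspondence, so it vanishes by Step 2. By Lemma 3.1 it also vanishes on a fibre above $t=0$.

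That fibre consists of two copies of $A_\theta$, on which $\gamma=\pm\langle Z;h^l,u\rangle\Omega$. By (H), $\langle Z;h^l,u\rangle=0$. The same argument applies to the transpose, which proves (3).

**Conclusion.** In Step 4 we have $|s-b|<s$. Starting from $s=l$ and iterating gives $\lambda_l\equiv\lambda_0\pmod2$. This contradicts Steps 1 and 3. ∎

## 6. Degenerating hypersurfaces

Let $n=m+k$. A **frame of degree $d$** consists of a locally closed embedding of a dense open set $A^\circ\subset A$ in $\mathbb A^{n+1}$, a good list $c_0,\dots,c_{k+1}$, and polynomials $\eta_j,\eta_j'$ $(1\le j\le k+1)$ vanishing on $A^\circ$, such that:

- $c_0$ is the restriction of a polynomial of degree at most $d$, and $\eta_j^2$ and $\eta_j\eta'_j$ have degree at most $d$;
- at the generic point of $A^\circ$, the $d\eta_j$ form a basis of the conormal space, and
$$d\eta_j'\equiv c_j\,d\eta_j\pmod{d\eta_1,\dots,d\eta_{j-1}}.$$

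A frame of degree $d$ is also a frame of every larger degree.

**Lemma 6.1.** *If a frame of degree $d$ exists in $\mathbb A^{n+1}$, then Theorem B holds for $(d,n)$.*

*Proof.* Suppose that a cycle $Z$ as in Theorem B acts by an odd integer $e$. Since $X$ is very general, $[Z]-e[\Delta_X]$ is a rational polynomial in the two hyperplane classes. So the affine part of $X$ has (D). If Theorem B fails, Lemma 3.2 therefore shows that $\{F=0,\ dF\ne0\}\subset\mathbb A^{n+1}$ has (D) for every polynomial $F$ of degree at most $d$.

After shrinking $A^\circ$, choose an open set $U\subset\mathbb A^{n+1}$ on which $(\eta_j):U\to\mathbb A^{k+1}$ is smooth with zero fibre $A^\circ$. We may also assume that the $c_j$ extend to $U$ and that
$$\eta'_j-c_j\eta_j\in(\eta_1,\dots,\eta_{j-1})+(\eta_1,\dots,\eta_{k+1})^2 .$$
Choose integers $w_1>\dots>w_{k+1}>w_1/2$, and put
$$\mathcal U=\{\eta_j=t^{w_j}y_j\text{ for all }j\}\subset U\times\mathbb A^{k+1}\times\mathbb A^1 .$$
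This is smooth over $\mathbb A^1$, with fibre $U$ for $t\ne0$ and fibre $A^\circ\times\mathbb A^{k+1}$ for $t=0$. The function $t^{-w_j}\eta'_j$ is regular on $\mathcal U$ and equals $c_jy_j$ at $t=0$.

For $\theta\in\Theta$, and using the polynomial lift of $c_0$, consider the regular function
$$F=\theta_0+\theta_0'c_0+\sum_{j\ge1}t^{-2w_j}\,\eta_j\,(\theta_j\eta_j+\theta_j'\eta_j').$$
For $t\ne0$ it is a polynomial of degree at most $d$. For $t=0$ it is $a_0+\sum_{j\geq1} a_jy_j^2$. Apply Lemma 3.2 to the locus where $F=0$ and the relative differential of $F$ is nonzero. It follows that every $V_\theta$ has (D), contradicting Proposition 5.1. ∎

**Proposition 6.2.** *Frames exist in degree $4$ for $n\ge136$, in degree $5$ for $n\ge38$, in degree $6$ for $n\ge12$, and in degree $7$ for $n\ge7$.*

*Proof.* Let $m$ be the least positive integer with $m\equiv n\pmod 2$ and $n-m+2\le2^m$. Put $k=n-m$ and define $r$ as in §5. Minimality and parity give $k+2\ge2^{m-2}$. Hence
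$$r\le m\le r+2,\qquad\text{and } m=r+2\text{ only if }k+2=2^r .$$
In particular $n\le2^r+r$. The four bounds on $n$ thus give $r\ge8$, $r\ge6$, $r\ge4$ and $r\ge3$ respectively. Note also that $k\ge2^{r-1}$.

We embed an open subset of $A$ by a list of rational functions. Write $[f]$ for the coordinate corresponding to $f$, with $[1]=1$. In the coordinates $[x_i],[v_i]$, the curve $E_i$ is cut out by a cubic. Alternatively, in the coordinates $[x_i],[x_i^{-1}],[v_i]$, it is cut out by the two *curve quadrics*
$$[x_i^{-1}][x_i]-1,\qquad[v_i]^2-[x_i]-[x_i^{-1}]-\tau_i .$$
Each further coordinate below comes with one equation $\eta$ that determines it, so the differentials of the equations are independent.

If fewer than $k+1$ equations have been used, we *pad* by adding coordinates that vanish on $A$. For such a coordinate $\eta$ we may take $\eta'=c\eta$, with any $c$ of degree at most $d-2$.

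In the first two cases put $R=\{1,\dots,r-2\}$ and $z=x_{r-1}$, and use the curve quadrics for all the $E_i$.

**Degree 4, $r\ge8$.** We list the equations in order.

(i) Put $f_0=1$, $f_i=x_i$ for $i\in R$, and $f_{r-1}=x_r$. For $i=1,\dots,r-1$, adjoin $[zf_i]$ and take
$$\eta=[zf_i]-[z][f_i],\qquad\eta'=[f_{i-1}][zf_i]-[zf_{i-1}][f_i],\qquad c=f_{i-1}.$$

(ii) Adjoin $[x_I]$ for all $I\subset R$ with $|I|\ge2$, in increasing order of $\sum_{i\in I}2^i$. Let $i<i'$ be the two smallest elements of $I$, and let $J$ be the symmetric difference of $I$ and $\{1,\dots,i'\}$. The map $I\mapsto J$ is injective, since $i,i'$ are the two smallest elements of $R\setminus J$. The sets $J$, $J\cup i$ and $I\setminus i$ all precede $I$. Take
$$\eta=[z][x_I]-[zx_i][x_{I\setminus i}],\qquad\eta'=\mu_I:=[x_J][x_I]-[x_{J\cup i}][x_{I\setminus i}].$$
Modulo the earlier equations, these are $z$ and $x_J$ times $[x_I]-\prod_{j\in I}[x_j]$. So $c=x_J/z$.

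(iii) There are $2^{r-3}-r+1\ge2r+4\ge2m$ unordered partitions $R=B\sqcup B'$ with $|B|,|B'|\ge2$. Assign a different one to each curve quadric. Write that quadric as $[p][p']-\ell$, with $\ell$ affine linear, and adjoin a new coordinate $w$ with value $x_Bp$. Take, in this order,
$$\eta=w-[x_B][p],\qquad\eta'=[x_{B'}]w-[x_R][p],\qquad c=x_{B'};$$
$$\eta=[p][p']-\ell,\qquad\eta'=w[p']-[x_B]\ell,\qquad c=x_B .$$

The monomials $c$ in (i)–(iii) represent distinct elements of $G_{r-1}$ and include $x_1$. In particular, there are at most $2^{r-1}\le k$ equations. Every squarefree monomial in $x_1,\dots,x_r$ is the product of some $[x_I]$, $I\subset R$, with one of $1,[z],[x_r],[zx_r]$. So padding and the choice of $c_0$ complete the list to a good one.

**Degree 5, $r\ge6$.** Adjoin $[zx_r]$ and the coordinates $[x_I]$ of (ii). For the latter take
$$\eta=[x_I]-[x_i][x_{I\setminus i}],\qquad\eta'=[z]\mu_I,\qquad c=zx_J .$$
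The remaining equations are $[zx_r]-[z][x_r]$ and the curve quadrics. Their number is $2m+1\le2^{r-2}+2$. For them take $\eta'=[c]\eta$, with distinct $c$ chosen among $x_r$, $zx_r$ and the $x_I$ with $I\subset R$.

There are at most $2^{r-1}+1\le k+1$ equations. Their classes are distinct, and at most two lie outside $G_{r-1}$. Since $k+2\ge|G_{r-1}|+2$, we can complete the list as before.

**Degree 6, $r\in\{4,5\}$.** Let the list consist of the squarefree monomials in $x_1,\dots,x_{r-1}$ and $k+2-2^{r-1}$ further squarefree monomials in $x_1,\dots,x_r$ of lowest possible degree. The number of its members of degree at most $2$ is
$$1+\binom r2+\min(r,\ k+2-2^{r-1}).$$
This is at least $2r+1$, and at least $2r+3$ if $k+2=2^r$. So it is at least $2m-1$.

Use the cubic for $E_m$, with $c=1$. Use the curve quadrics for the other curves, with distinct members $c$ of degree $1$ or $2$. In each case take $\eta'=c\eta$. Let $c_0$ be a member of largest degree; that degree is $3$, $4$ or $5$. The remaining members have degree at most $4$ and are obtained by padding.

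**Degree 7, $r=3$.** Here either $k=4$ and $m\le4$, or $k=6$ and $m\le5$. Use the cubics for $E_1,E_2,E_3$, with $c=x_1,x_2,x_3$, and the curve quadrics for the other curves. This gives $2m-3\le k+1$ equations. Take $\eta'=c\eta$ throughout. The curve quadrics, the padding coordinates and $c_0$ can each be assigned any squarefree monomial in $x_1,x_2,x_3$. So the list can be made good. ∎

Lemma 6.1 and Proposition 6.2 prove Theorem B, and with it Theorem A.
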